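\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial}
\newcommand{\bD}{\mathbb D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\bL}{\mathbf L}
\newcommand{\sE}{\mathsf E}
\newcommand{\fu}{\mathfrak u}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sm}{\mathrm{sm}}

\begin{document}
\title{On the singularity of analytic torsion and of small eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a compact K\"ahler manifold fibered over a curve, a fiber with arbitrary singularities, and an arbitrary holomorphic Hermitian vector bundle on the total space. We prove that the analytic torsion of the nearby fibers is asymptotic to $C|t|^{2\kappa}(\log|t|^{-2})^{\rho}$. Each nonzero eigenvalue of the Dolbeault Laplacian that tends to zero has a leading term of the same form. All the exponents are computed algebraically. For a fiber with normal crossings we obtain a gluing formula in terms of the analytic torsions of the strata.
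\end{abstract}

\maketitle

\section{\bf Introduction}

Let $(X,g_X)$ be a compact K\"ahler manifold of dimension $n+1\ge2$. Let $\pi\colon X\to S$ be a holomorphic map to a compact Riemann surface, nonconstant on each component of $X$. Fix a critical value $0\in S$ and a coordinate disc $\mathcal U=\{|t|<1\}$ around it that contains no other critical value. Write $X_t=\pi^{-1}(t)$. The fiber $X_0$ may be nonreduced and may have any singularities.

Let $(\xi,h_\xi)$ be a holomorphic Hermitian vector bundle on $X$. For $t\neq0$, denote by $\Box^q_t$ the Dolbeault Laplacian on $\xi$-valued $(0,q)$-forms on $(X_t,g_X|_{X_t})$. The analytic torsion is the product of zeta-regularized determinants
$$
\tau(X_t,\xi)=\prod_q({\det}'\Box_t^q)^{(-1)^qq}.
$$
On $\lambda(\xi)=\bigotimes_q(\det R^q\pi_*\xi)^{(-1)^q}$, the Quillen metric and the $L^2$-metric are related by $\|\cdot\|_Q^2=\tau\,\|\cdot\|^2_{L^2}$. Yoshikawa \cite[Th.\,1.1]{Y1} proved that a frame $\sigma$ of $\lambda(\xi)$ on $\mathcal U$ satisfies
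\begin{equation}\label{Y}
\log\|\sigma(t)\|_Q^2=\alpha(\xi)\log|t|^2+(\text{a continuous function on }\mathcal U),
\end{equation}
where
$$
\alpha(\xi)=\int_{E_0}\gamma^*\Big\{{\rm Td}(U)\frac{{\rm Td}(H)-1}{c_1(H)}\Big\}\ch(\xi).
$$
Here $\gamma$ is the Gauss map $x\mapsto\ker d\pi_x$, made holomorphic on a modification of $X$. The divisor $E_0$ is the part over $X_0$ of the zero divisor of $d\pi$ on that modification, and $U$, $H$ are the universal subbundle and quotient bundle.

Formula \eqref{Y} does not determine the behavior of the torsion itself, because the $L^2$-metric is defined by harmonic forms on the degenerating fibers. In this article we determine that behavior for every $\xi$.

We first introduce the algebraic data. By semistable reduction \cite{KKMS}, which applies to complex spaces, there are an integer $N\ge1$, a complex manifold $Y$ and a projective modification
$$
\hat\mu=(\mu,f)\colon Y\longrightarrow X':=\{(x,s)\in X\times\bD;\ \pi(x)=s^N\},\qquad\bD=\{|s|<1\},
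$$
with the following properties. It is an isomorphism over $s\ne0$, and $Y_0=f^{-1}(0)=\sum D_i$ is a reduced divisor with simple normal crossings. Put
$$
D_I=\bigcap_{i\in I}D_i,\qquad D^{(k)}=\bigcup_{|I|=k+1}D_I,\qquad\omega_f=K_Y\otimes f^*K_{\bD}^{-1},\qquad F=\xi^\vee .
$$
Define coherent sheaves on $X\times\bD$ by
$$
\cW_k=\hat\mu_*(\mathcal I_{D^{(k+1)}}\,\omega_f)\otimes F\quad(-1\le k\le n),\qquad
\cQ=(\omega_{X'/\bD}\otimes F)/\cW_n .
$$
Then $s\cW_n=\cW_{-1}\subset\cW_0\subset\dots\subset\cW_n$, and $\cQ$ is supported over $s=0$.

Let $p\colon X\times\bD\to\bD$ be the projection. Let $\hbar^{n+1}=s$, and grade the ring $\mathbb C\{\hbar\}$ by the exponent of $\hbar$ modulo $n+1$. The above inclusions make
$$
M^q:=\bigoplus_{k=0}^n\hbar^k\,(R^qp_*\cW_k)_0
$$
a finitely generated graded $\mathbb C\{\hbar\}$-module. It is a direct sum of cyclic modules with homogeneous generators. We call the degree of a generator, taken in $\{0,\dots,n\}$, the \emph{weight} of the summand. A torsion summand $\mathbb C\{\hbar\}/(\hbar^d)$ of weight $k'$ has \emph{type} $(a,b)$, where
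$$
d+k'=(n+1)a+k,\qquad0\le k\le n,\qquad b=k'-k.
$$
Let $w_q$ be the sum of the weights of the free summands of $M^q$. Let $\ell_q$ be the length of the torsion submodule of $(R^qp_*\cW_n)_0$.

Our main results are the following two theorems.

\begin{theorem}\label{A}
There is a real constant $c$ such that, as $t\to0$,
$$
\log\tau(X_t,\xi)=\kappa\log|t|^2+\rho\log\log|t|^{-2}+c+o(1),
$$
where
$$
\kappa=\alpha(\xi)-\frac{(-1)^n}{N}\Big(\chi(\cQ)+\sum_q(-1)^q\ell_q\Big),\qquad
\rho=\sum_q(-1)^{n-q}w_q .
$$
\end{theorem}

\begin{theorem}\label{B}
There is $\epsilon_0>0$ with the following property. For small $t\ne0$, the eigenvalues of $\Box_t^q$ in $(0,\epsilon_0]$, counted with multiplicity, can be indexed by the torsion summands of $M^{n-q}\oplus M^{n-q+1}$. The eigenvalue attached to a summand of type $(a,b)$ is
$$
(C+o(1))\,|t|^{2a/N}\,(\log|t|^{-2})^{b}\qquad(t\to0)
$$
for some constant $C>0$. One has $-n\le b\le n-1$, and $b<0$ if $a=0$.
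\end{theorem}

Let $\tau_\sm(X_t,\xi)$ be the factor of $\tau(X_t,\xi)$ contributed by the eigenvalues in $(0,\epsilon_0]$. The exponents of $\tau/\tau_\sm$ depend on $\xi$ only through its Chern character (Theorem \ref{top}). For normal crossings, the constant term comes from the spectra of the strata.

\begin{theorem}\label{C}
Assume that $X_0=\sum D_i$ is reduced with simple normal crossings, and give the strata the metrics induced by $g_X$. Then
$$
\begin{aligned}
\log\frac{\tau(X_t,\xi)}{\tau_\sm(X_t,\xi)}
={}&\sum_{I\neq\emptyset}(-1)^{|I|-1}\Big\{\log\tau(D_I,\xi)+(|I|-1)\chi(D_I,\xi)\log\log|t|^{-2}\Big\}\\
&+\alpha(\xi)\log|t|^2+A+o(1).
\end{aligned}
$$
The constant $A$ depends on $(\xi,h_\xi)$ only through the restriction of the form $\ch(\xi,h_\xi)$ to an arbitrarily small neighborhood of ${\rm Sing}\,X_0$.
\end{theorem}

Bismut--Bost \cite{BB} studied Quillen metrics and determinants of Laplacians for nodal degenerations of curves. Bismut \cite{Bi} computed the limit of the Quillen metric in any dimension when $\pi$ is locally $z_0z_1$. In higher dimension, the earlier results on the torsion known to us rest on Hodge theory or on positivity. Eriksson--Freixas i Montplet--Mourougane \cite{EFM} treat the bundles $\Omega^p_{X_t}$; see also \cite{EF} for $\cO_{X_t}$. Yoshikawa \cite{Y2}, \cite{Y3} treats $K_{X_t}\otimes F$ for projective degenerations with $F$ Nakano semi-positive, and he also allows a group action. By Serre duality this is the case of Theorem \ref{A} in which $\xi^\vee$ is Nakano semi-positive. Theorem \ref{A} needs neither positivity nor projectivity.

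For the Laplacian on functions, Gromov \cite{Gr} proved a polynomial lower bound for the first eigenvalue. The exact order $1/\log|t|^{-1}$ of the small eigenvalues is due to Dai--Yoshikawa \cite{DY} for curves and to Cao \cite{Cao} in higher dimension. Theorem \ref{B} covers all degrees and all bundles. The order $1/\log|t|^{-1}$ does not persist in this generality: the orders $(\log|t|^{-1})^{-k}$ with $k\le n-1$ occur, and so does $|t|^2\log|t|^{-1}$ (Section 8).

The proofs use \eqref{Y} and a comparison of the low part of the Dolbeault complex with a finite algebraic complex. Several ingredients have precedents. H\"ormander's estimate for $(n,q)$-forms was applied to singular varieties by Pardon--Stern \cite{PS}. Fiber integrals like those of Section 9 appear in \cite{BJ}. Farber \cite{Fa} related the singularities of analytic torsion to torsion modules, for families of elliptic complexes on a fixed manifold. Le Peutrec--Nier--Viterbo \cite{LNV} indexed the small eigenvalues of Witten Laplacians by a bar code.

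Section 2 puts the direct images of the $\cW_k$ in normal form. Sections 3 and 4 compute the limit of the Dolbeault complexes and of their $L^2$-norms. Theorems \ref{B}, \ref{A} and \ref{C} are proved in Sections 5, 6 and 7. Section 8 treats special cases and examples, and Section 9 contains two estimates for fiber integrals.

We identify $Y_s=f^{-1}(s)$ with $X_{s^N}$ for $s\neq0$, and we put $L=\log|s|^{-2}$. The Hodge star operator identifies $\Box^{n-q}_t$ with the Dolbeault Laplacian on $(0,q)$-forms with values in $K_{Y_s}\otimes F$. From now on we work with the latter operator and denote it by $\Delta_s^q$.

\section{\bf The weight filtration}

Near a point lying on exactly $r+1$ components of $Y_0$, there are coordinates with $f=z_0\cdots z_r$. There $\omega_f$ is generated by
\begin{equation}\label{gen}
\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}\wedge dz_{r+1}\wedge\dots\wedge dz_n .
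\end{equation}
For $|I|=k+1$, the Poincar\'e residue $\res_I$ identifies $\omega_f|_{D_I}$ with the sheaf of top degree forms on $D_I$ with logarithmic poles along $D^{(k+1)}$. Put
$$
\cG_k=\cW_k/\cW_{k-1},\qquad\cG=\bigoplus_{k=0}^n\cG_k .
$$
These sheaves are killed by $s$, so they are coherent sheaves on $X$. The residues give an injection
\begin{equation}\label{inj}
\cG_k\hookrightarrow\bigoplus_{|I|=k+1}\mu_*K_{D_I}\otimes F ,
\end{equation}
which is bijective if $\hat\mu$ is an isomorphism. In particular $H^q(X,\cG_k)=0$ for $q>n-k$.

Let $B$ be a smooth Hermitian bundle on $Y$. A smooth section of $\omega_f\otimes B$ has \emph{weight} $\le k$ if it vanishes on $D^{(k+1)}$. Let $\Phi=(\phi_0,\dots,\phi_n)$ be a tuple of smooth sections near $Y_0$, with $\phi_k$ of weight $\le k$. Put
$$
\Phi_s=\sum_kL^{-k/2}\phi_k|_{Y_s},\qquad
\Phi_\infty=(\res_I\phi_{|I|-1})_I\in\bigoplus_IL^2(D_I,K_{D_I}\otimes B).
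$$
On the summands with $|I|=k+1$, we multiply the usual inner product by $c_k=(2\pi)^k/k!$. By Lemma \ref{fib} below, any two such tuples satisfy
\begin{equation}\label{lim}
\lim_{s\to0}(\Phi_s,\Psi_s)=(\Phi_\infty,\Psi_\infty).
\end{equation}
Indeed, that lemma shows that a cross term with indices $k<k'$ is $O(L^{(k-k')/2})$.

Fix a finite cover $\{V_\nu\}$ of $X$ by Stein open sets. Let $C^\bullet(\cW_k)$ be the direct limit, as $r\to0$, of the \v Cech complexes of $\cW_k$ for the covers $\{V_\nu\times\{|s|<r\}\}$. Denote its differential by $\delta$. By Cartan's Theorem B, its cohomology is $(R^\bullet p_*\cW_k)_0$, and $C^\bullet(\cW_k)/C^\bullet(\cW_{k-1})$ is the \v Cech complex of $\cG_k$.

\begin{lemma}\label{nf}
There are finitely many cochains $e_i\in C^{q_i}(\cW_{k_i})$ with the following properties.
\begin{enumerate}
\item Each free summand of $M^q$ of weight $k$ contributes one cocycle, with $(q_i,k_i)=(q,k)$. Each torsion summand of $M^{q+1}$ of type $(a,b)$ contributes a pair
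$$
y\in C^q(\cW_k),\qquad z\in C^{q+1}(\cW_{k+b}),\qquad\delta y=s^az .
$$
There are no other $e_i$.
\item Each $e_i$ is a cocycle modulo $\cW_{k_i-1}$. The resulting classes $x_i\in H^{q_i}(X,\cG_{k_i})$ form a basis of $H^\bullet(X,\cG)$.
\item The free $\mathbb C\{s\}$-complex with basis $\{e_i\}$ maps quasi-isomorphically to $C^\bullet(\cW_n)$.
\end{enumerate}
Moreover $-n\le b\le n-1$, and $b<0$ if $a=0$.
\end{lemma}

\begin{proof}
The graded complex $\widetilde C=\bigoplus_k\hbar^kC^\bullet(\cW_k)$ has no $\hbar$-torsion. Its cohomology is $M^\bullet$, which is finitely generated by Grauert's theorem. The quotient $\widetilde C/\hbar\widetilde C$ is the \v Cech complex of $\cG$. Every nonzero homogeneous element of $\mathbb C\{\hbar\}$ is a power of $\hbar$ times a unit. Hence the Smith normal form of a homogeneous presentation gives the cyclic decomposition used in Section 1.

Represent the generator of each summand by a cocycle $\hbar^{k'}z$. If the summand is $\mathbb C\{\hbar\}/(\hbar^d)$, then $\hbar^{d+k'}z=\hbar^ks^az$ equals $\delta(\hbar^ky)$ for some cochain $y$ of $\cW_k$. This gives (1).

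By construction, the free graded complex with basis $\{\hbar^{k_i}e_i\}$ maps quasi-isomorphically to $\widetilde C$. Taking the part of degree $n$ gives (3). Both complexes are torsion free, so the map remains a quasi-isomorphism modulo $\hbar$. Since $d\ge1$, the differential of the free complex vanishes modulo $\hbar$. This gives (2).

The module $M^0$ is torsion free, so the cochain $z$ of a pair has degree at least $1$. Its class in the cohomology of $\cG_{k'}$ is nonzero, so $k'\le n-1$. Thus $-n\le b\le n-1$. If $a=0$, then $b=-d$.
\end{proof}

\section{\bf The limit of the Dolbeault complexes}

Let $\fu$ be an ultrafilter on $\bD\setminus\{0\}$ converging to $0$. A function has a limit as $s\to0$ if and only if its limit along $\fu$ is independent of $\fu$.

For an open set $V\subset X$, consider families $u=(u_s)$ of $(0,q)$-forms on $Y_s\cap\mu^{-1}(V)$, with values in $K_{Y_s}\otimes F$, such that
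$$
\lim_\fu(\|u_s\|+\|\db u_s\|)<\infty .
$$
The norms are $L^2$-norms, and $\db$ is taken in the sense of distributions. Let $\bL^q(V)$ be the space of these families modulo those for which the limit is $0$. Put $\|u\|=\lim_\fu\|u_s\|$. The sheaves $\mathcal L^q$ associated with $\bL^q$ form a complex of $C^\infty_X$-modules. A partition of unity shows that $\Gamma(X,\mathcal L^q)=\bL^q(X)$.

Fix a finite atlas of relatively compact charts of $X$ on which $F$ is trivialized. Coordinate balls refer to this atlas.

\begin{lemma}\label{hor}
There is a constant $C$ with the following property. Let $V$ be a Stein open subset of a coordinate ball of radius $\epsilon$, and let $u\in\bL^q(V)$ satisfy $\db u=0$. If $q\ge1$, then $u=\db w$ with $w\in\bL^{q-1}(V)$ and $\|w\|\le C\epsilon\|u\|$. If $q=0$, then $u$ is represented by a family of holomorphic forms.
\end{lemma}

\begin{proof}
The manifold $Y_s\cap\mu^{-1}(V)$ is Stein. Its metric and that of $F$ are equivalent to the Euclidean metric and the flat metric, uniformly in $s$. Apply H\"ormander's theorem for $(n,q)$-forms \cite[VIII, Th.\,6.1]{De} with the weight $\epsilon^{-2}|z|^2$, where $z$ is centered at the center of the ball. It shows that every closed $L^2$ form $v$ of degree $q\ge1$ equals $\db w$ with $\|w\|\le C\epsilon\|v\|$. The constant is independent of $s$.

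Apply this first to $v=\db u_s$, whose norm tends to $0$. Subtracting the solution, we may assume $\db u_s=0$. If $q\ge1$, apply it again to $v=u_s$.
\end{proof}

Define $j\colon\cG\to\mathcal L^0$ by sending the class of $(v_0,\dots,v_n)\in\bigoplus\cW_k$ to the family $\sum_kL^{-k/2}v_k|_{Y_s}$. Apply \eqref{lim} after multiplying by a cutoff function on $X$. Together with \eqref{inj}, it shows that $j$ is well defined and injective.

\begin{lemma}\label{ker}
The image of $j$ is the kernel of $\db\colon\mathcal L^0\to\mathcal L^1$.
\end{lemma}

\begin{proof}
The statement is local, so we may assume that $F$ is the trivial line bundle. By Lemma \ref{hor}, it suffices to consider holomorphic $n$-forms $u_s$ of bounded norm on $Y_s\cap\mu^{-1}(V)$, where $V$ is a ball. Put $\Omega=\mu^{-1}(V)$.

{\bf (Step 1)} We use the Ohsawa--Takegoshi theorem \cite{OT} in the following form. Let $h$ be a holomorphic function on a Stein manifold, with $|h|<2$ and with $dh\ne0$ along $h^{-1}(0)$. For each holomorphic top degree form $u$ on $h^{-1}(0)$, the form $u\wedge dh$ extends to a holomorphic top degree form of $L^2$-norm at most $C\|u\|$. The constant $C$ is absolute.

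The manifold $\Omega\setminus Y_0$ is a closed submanifold of $V\times(\bD\setminus\{0\})$, so it is Stein. Apply the theorem there with $h=f-s$. Square integrable holomorphic top degree forms extend across $Y_0$. We obtain sections $v_s\in\Gamma(\Omega,\omega_f)$ with $v_s|_{Y_s}=u_s$, uniformly bounded on compact subsets of $\Omega$. By Lemma \ref{neck} below,
\begin{equation}\label{small}
v_s|_{D^{(k)}}=O(L^{-k/2})
\end{equation}
uniformly on compact subsets of $\Omega\cap D^{(k)}$.

{\bf (Step 2)} Restriction to $D^{(k)}$ is a morphism of coherent sheaves $\cW_n\to\hat\mu_*(\omega_f|_{D^{(k)}})$ with kernel $\cW_{k-1}$. Since $V\times\bD$ is Stein, the induced map on sections over $V\times\bD$ has closed range for the canonical Fr\'echet topologies \cite[Ch.\,V, \S6]{GR}. These are the topologies of compact convergence on $\Omega$ and on $\Omega\cap D^{(k)}$. Indeed, the canonical topologies are at least as fine, and the open mapping theorem applies.

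Choose a smaller ball $V'\Subset V$ and a disc $\bD'\Subset\bD$ around $0$. Put $\Omega'=\hat\mu^{-1}(V'\times\bD')$. By the open mapping theorem and \eqref{small}, for $1\le k\le n$ there are sections $v_s^{(k)}$ of $\cW_n$ such that
$$
v_s-v_s^{(k)}\in\cW_{k-1},\qquad\sup_{\Omega'}|v_s^{(k)}|=O(L^{-k/2}).
$$
Put $v_s^{(0)}=v_s$, $v_s^{(n+1)}=0$ and $v_{k,s}=L^{k/2}(v_s^{(k)}-v_s^{(k+1)})$. Then $v_{k,s}$ is a section of $\cW_k$, it is bounded on $\Omega'$ uniformly in $s$, and $v_s=\sum_kL^{-k/2}v_{k,s}$.

{\bf (Step 3)} By Montel's theorem, $v_{k,s}$ converges along $\fu$ to a section $v_k$ of $\cW_k$. The convergence holds in $C^1$ on compact subsets of $\Omega'$. By the last assertion of Lemma \ref{fib}, $L^{-k/2}(v_{k,s}-v_k)|_{Y_s}$ tends to $0$ in $L^2$ over compact subsets of $V'$. Hence $u=j(v_0,\dots,v_n)$ on $V'$.
\end{proof}

Let $\{\theta_\nu\}$ be a partition of unity subordinate to a finite Stein cover of $X$. For a \v Cech $l$-cochain $c$ with values in $\mathcal L^\bullet$, put
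$$
\sE(c)=\sum_{\nu_0,\dots,\nu_l}\theta_{\nu_0}\,\db\theta_{\nu_1}\wedge\dots\wedge\db\theta_{\nu_l}\wedge c_{\nu_0\dots\nu_l}.
$$
Since $\sum\theta_\nu=1$, we have
\begin{equation}\label{chain}
\db\,\sE(c)=\sE(\delta c)+(-1)^l\sE(\db c).
\end{equation}
The same definition and the same identity apply to cochains of forms on a single fiber.

\begin{proposition}\label{coh}
The map $c\mapsto\sE(jc)$ induces an isomorphism
$$
H^q(X,\cG)\cong H^q(\bL^\bullet(X))
$$
which does not depend on the cover or on the partition of unity.

Moreover, let $u\in\bL^q(X)$ be a cocycle and let $\epsilon>0$ be small. There are a cover, a partition of unity, a cocycle $c$ of $\cG$ and an element $w\in\bL^{q-1}(X)$ such that
\begin{equation}\label{zig}
u=\sE(jc)+\db w,\qquad\|\sE(jc)\|\le C\|u\|,\qquad\|w\|\le C\epsilon\|u\|.
\end{equation}
The constant $C$ is independent of $\epsilon$.
\end{proposition}

\begin{proof}
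By Lemmas \ref{hor} and \ref{ker}, $\mathcal L^\bullet$ is a fine resolution of $\cG$. By \eqref{chain}, $\sE$ is a chain map from the total \v Cech complex of $\mathcal L^\bullet$ to $\bL^\bullet(X)$. It is a left inverse of the restriction map, which is a quasi-isomorphism. This proves the first assertion.

The second assertion is clear for $q=0$, so let $q\ge1$. Cover $X$ by coordinate balls of radius $\epsilon$, each meeting at most $C$ others. Choose the partition of unity so that $|d\theta_\nu|\le C/\epsilon$. Give cochains the $\ell^2$-sum of the norms of their components.

Lemma \ref{hor} yields successively $l$-cochains $w^l$ with values in $\bL^{q-1-l}$, for $0\le l\le q-1$, such that
$$
\db w^0=u,\qquad(-1)^l\db w^l=-\delta w^{l-1},\qquad\|w^l\|\le C\epsilon^{l+1}\|u\| .
$$
The cocycle $-\delta w^{q-1}$ is $\db$-closed, so it equals $jc$ for a cocycle $c$ of $\cG$. Its norm is at most $C\epsilon^q\|u\|$. Put $w=\sum_l\sE(w^l)$. Then \eqref{chain} gives $\db w=u-\sE(jc)$. The bounds follow because $\sE$ has norm at most $C\epsilon^{-l}$ on $l$-cochains.
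\end{proof}

\begin{proposition}\label{gap}
Let $\lambda_1(s)\le\lambda_2(s)\le\cdots$ be the eigenvalues of $\Delta^q_s$, including the zero eigenvalues. Let $m=\dim H^q(X,\cG)$. Then $\lambda_i(s)\to0$ for $i\le m$, and $\liminf_{s\to0}\lambda_{m+1}(s)>0$.

Let $P_s$ be the spectral projection onto the first $m$ eigenvalues. For every $\fu$ and every cocycle $u\in\bL^q(X)$, the family $Pu=(P_su_s)$ is cohomologous to $u$. It vanishes if $u$ is a coboundary.
\end{proposition}

\begin{proof}
Fix $\fu$. Orthonormal eigenforms whose eigenvalues tend to $0$ along $\fu$ define cocycles in $\bL^q(X)$. Their images under $\db^*$ tend to $0$, so they are orthogonal to all coboundaries. Hence they are linearly independent in cohomology. Their number $m'$ is therefore at most $m$, and $\lim_\fu\lambda_{m'+1}>0$.

Let $P_s$ be the projection onto the first $m'$ eigenvalues. By the orthogonality just noted, $P$ kills coboundaries. For a cocycle $u$, write the Hodge decomposition
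$$
(1-P_s)u_s=\db w_s+u_s',
$$
with $w_s$ and $u'_s$ coexact. Then
$$
\lambda_{m'+1}\|w_s\|^2\le\|u_s\|^2,\qquad\lambda_{m'+1}\|u'_s\|^2\le\|\db u_s\|^2\to0,\qquad\|\db u'_s\|\le\|\db u_s\| .
$$
So $(1-P)u$ is a coboundary, and $m'=m$. Since $\fu$ was arbitrary, the proposition follows.
\end{proof}

Fix $\epsilon_0>0$ smaller than $\liminf\lambda_{m+1}$ in every degree. For small $s$, $P_s$ is the spectral projection of $\Delta_s$ for $[0,\epsilon_0]$. In particular it commutes with $\db$.

\section{\bf The limit of the $L^2$-norms}

In this section we show that the norm induced by $P$ on $H^q(X,\cG)$ does not depend on $\fu$.

Apply the notation of Section 2 to $B=\mu^*(\Lambda^{0,q}T^*X\otimes F)$. We call the tuples $\Phi$ \emph{test families}, and we denote by $\mathcal H$ the Hilbert space containing the $\Phi_\infty$. These vectors are dense in $\mathcal H$. Restricting covectors of $X$ to $Y_s$ turns $\Phi_s$ into a $(0,q)$-form on $Y_s$ and does not increase its norm. This restriction is understood whenever $\Phi_s$ is paired with a form on $Y_s$.

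By \eqref{lim} and the Riesz theorem, every bounded family $u$ has a \emph{weak limit} $u_\infty\in\mathcal H$, characterized by
\begin{equation}\label{weak}
\lim_\fu(\Phi_s,u_s)=(\Phi_\infty,u_\infty)
\end{equation}
for all test families $\Phi$. It satisfies $\|u_\infty\|\le\|u\|$.

The metric gives a linear isomorphism $\flat\colon T^{1,0}X\to\Lambda^{0,1}T^*X$. For $y\in D_I$, put $T_y=d\mu(T_yD_I)$. Let $\Pi$ be the orthogonal projection of $\mathcal H$ that acts at $y$ by projecting $\Lambda^{0,q}T^*X$ onto $\Lambda^q(T_y^\flat)$. Pointwise, its kernel consists of the covectors whose restriction to $T_y$ vanishes.

We use two kinds of test families. An \emph{elementary} family is a finite sum of terms $L^{-k/2}\mu^*\beta\otimes v$. Here $\beta$ is a smooth $(0,q)$-form with compact support in an open set $V\subset X$, and $v$ is a section of $\cW_k$ near $V\times\{0\}$. The operator $\db$ preserves elementary families. By Theorem B, $\sE(jc)$ is represented by an elementary family for every cochain $c$ of $\cG$.

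To define the second kind, let $T_f$ be the relative logarithmic tangent bundle of $f$. Let $\psi_k$ be a smooth section of $\Lambda^qT_f\otimes\omega_f\otimes\mu^*F$ whose support is disjoint from $D^{(k+1)}$. Applying $\flat\circ d\mu$ to the factor $T_f$ gives a test family $\Psi=(\psi_0^\flat,\dots,\psi_n^\flat)$. We call such families \emph{tangential}.

\begin{lemma}\label{tan}
If $\Psi$ is tangential, then $\Psi_s$ takes values in $\Lambda^q(TY_s)^\flat$, and $\|\db^*\Psi_s\|$ is bounded. The vectors $\Psi_\infty$ form a dense subspace of $\Pi\mathcal H$.
\end{lemma}

\begin{proof}
The image of $T_f$ in $TY$ is $TY_s$ at points of $Y_s$, and it is $TD_I$ at points of $D_I\setminus D^{(|I|)}$. Also $d\mu|_{TD_I}$ has locally constant rank on an open set of full measure. This gives the first and the last assertion.

By contraction, $\psi_k$ corresponds to a smooth $\mu^*F$-valued relative logarithmic $(n-q,0)$-form $\hat\psi_k$. For a form $u$ on $Y_s$, the product $(u,\psi_k^\flat)$ is a universal constant times $\int_{Y_s}u\wedge\overline{\hat\psi_k}$, where the coefficients are paired by the metric of $F$. By Stokes' theorem, $\db^*\psi_k^\flat=(\psi'_k)^\flat$, where $\hat\psi'_k$ is a constant multiple of $\nabla^{1,0}\hat\psi_k$. This is again a smooth relative logarithmic form with support disjoint from $D^{(k+1)}$. So $\db^*\Psi_s$ comes from a test family, and it is bounded by \eqref{lim}.
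\end{proof}

\begin{lemma}\label{nor}
Let $u$ be a bounded family such that $\|\db^*u_s\|$ is bounded. For every elementary family $\Theta$,
$$
\lim_\fu(\Theta_s,u_s)=(\Pi\Theta_\infty,u_\infty).
$$
\end{lemma}

\begin{proof}
For $q=0$ we have $\Pi=1$, so let $q\ge1$.

{\bf (Step 1)} Let $\varphi$ be a real smooth function on $X$, and let $\Theta'$ be an elementary family of degree $q-1$. Choose $\eta\in C_c^\infty(\mathbb R)$ with $\eta'(0)=1$, and put $\varphi_\epsilon=\epsilon\,\eta(\varphi/\epsilon)$. Then
$$
(\db(\varphi_\epsilon\Theta'_s),u_s)=(\varphi_\epsilon\Theta'_s,\db^*u_s)=O(\epsilon).
$$
By \eqref{weak}, this gives $(\eta'(\varphi/\epsilon)\,\db\varphi\wedge\Theta'_\infty,u_\infty)=O(\epsilon)$. Letting $\epsilon\to0$, we obtain by dominated convergence
$$
(1_{\{\varphi=0\}}\,\db\varphi\wedge\Theta'_\infty,u_\infty)=0 .
$$
We may multiply $\Theta'$ by any smooth function on $X$. So the complex measure on $X$ obtained by pushing forward the integrand is zero. Therefore
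\begin{equation}\label{meas}
(1_G\,\db\varphi\wedge\Theta'_\infty,u_\infty)=0\qquad\text{for every Borel set }G\subset\{\varphi=0\}.
\end{equation}

{\bf (Step 2)} Let $Z$ range over the images under $\mu$ of the connected components of the $D_I$. Let $Z^\circ$ be the regular part of $Z$, minus those images that do not contain $Z$. The sets $Z^\circ$ are pairwise disjoint. On a component with image $Z$, almost every point $y$ satisfies $\mu(y)\in Z^\circ$ and $T_y=T_{\mu(y)}Z$.

Near a point of $Z^\circ$, choose coordinates with $Z=\{z_1=\dots=z_r=0\}$. For a smooth form $\beta$ on $X$, the form $(1-\Pi)\beta$ along $Z$ can be written as $\sum_{i\le r}d\bar z_i\wedge\beta_i$ with $\beta_i$ smooth. Now $d\bar z_i=\db(2\,{\rm Re}\,z_i)$, and ${\rm Re}\,z_i$ vanishes on $Z$. After inserting cutoff functions, \eqref{meas} shows that the measure
$$
G\longmapsto(1_G(1-\Pi)\Theta_\infty,u_\infty)
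$$
vanishes locally on each $Z^\circ$. This measure is carried by $\bigcup Z^\circ$, so it is zero. The lemma follows from \eqref{weak}.
\end{proof}

For $x\in H^q(X,\cG)$, consider the elementary families of the form $\sE(jc)+\db\Theta'$. Here $c$ is a cocycle representing $x$, the Stein cover and the partition of unity are arbitrary, and $\Theta'$ is any elementary family. Let $\mathcal A(x)$ be their convex hull, and put
$$
|x|_\infty=\inf\{\|\Pi\Theta_\infty\|;\ \Theta\in\mathcal A(x)\}.
$$
This definition does not involve $\fu$.

\begin{theorem}\label{norm}
For every $\Theta\in\mathcal A(x)$, we have $\lim_{s\to0}\|P_s\Theta_s\|=|x|_\infty$. This number is positive if $x\ne0$.
\end{theorem}

\begin{proof}
Fix $\fu$. Every $\Theta\in\mathcal A(x)$ is a cocycle with class $x$. By Proposition \ref{gap}, $u=P\Theta$ does not depend on the choice of $\Theta$, and it also has class $x$. In particular $\|u\|>0$ if $x\ne0$. It remains to prove that $\|u\|=|x|_\infty$.

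By Lemma \ref{nor},
$$
\|u\|^2=\lim_\fu(\Theta_s,u_s)\le\|\Pi\Theta_\infty\|\,\|u\| .
$$
Hence $\|u\|\le|x|_\infty$.

For the converse, use \eqref{zig} to write $u=\Theta^\epsilon+\db w^\epsilon$ with $\Theta^\epsilon\in\mathcal A(x)$. Let $\Psi$ be tangential. By the first assertion of Lemma \ref{tan}, restricting covectors to $Y_s$ does not change $(\Theta^\epsilon_s,\Psi_s)$. So \eqref{lim} gives
$$
(\Theta_\infty^\epsilon,\Psi_\infty)=\lim_\fu(\Theta_s^\epsilon,\Psi_s)=(u_\infty,\Psi_\infty)-\lim_\fu(w_s^\epsilon,\db^*\Psi_s).
$$
The middle term is at most $C\|u\|\,\|\Psi_\infty\|$ in absolute value. By density, $\|\Pi\Theta^\epsilon_\infty\|\le C\|u\|$. For fixed $\Psi$, the last term is $O(\epsilon)$. Hence $\Pi\Theta_\infty^\epsilon$ converges weakly to $\Pi u_\infty$ as $\epsilon\to0$. By Mazur's lemma, suitable convex combinations converge in norm. Since $\mathcal A(x)$ is convex,
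$$
|x|_\infty\le\|\Pi u_\infty\|\le\|u\| .\qedhere
$$
\end{proof}

\section{\bf Behavior of the small eigenvalues}

For the cochains $e_i$ of Lemma \ref{nf} and for small $s\neq0$, put
$$
\varepsilon_i(s)=L^{-k_i/2}P_s\sE(e_i|_{Y_s}).
$$

\begin{theorem}\label{model}
For small $s$, the forms $\varepsilon_i(s)$ are a basis of the image of $P_s$. Their Gram matrix converges to a positive definite matrix as $s\to0$. For a pair $(y,z)$ of type $(a,b)$,
\begin{equation}\label{diag}
\db\varepsilon_y=s^aL^{b/2}\varepsilon_z ,
\end{equation}
and $\db\varepsilon_i=0$ for all the other $e_i$.
\end{theorem}

\begin{proof}
Let $\zeta_i$ be complex numbers, indexed by the $i$ with $q_i=q$. The family $\sum\zeta_iL^{-k_i/2}\sE(e_i)$ belongs to $\mathcal A(\sum\zeta_ix_i)$. By Theorem \ref{norm},
$$
\Big\|\sum\zeta_i\varepsilon_i(s)\Big\|\longrightarrow\Big|\sum\zeta_ix_i\Big|_\infty .
$$
By polarization and Lemma \ref{nf}(2), the Gram matrix has a positive definite limit. By Proposition \ref{gap}, the number of the $\varepsilon_i$ is the rank of $P_s$. The last assertion follows from Lemma \ref{nf}(1), from \eqref{chain}, and from $\db P_s=P_s\db$.
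\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\db_q$ denote $\db$ on the image of $P_s$ in degree $q$. The eigenvalues of $\Delta_s^q$ in $(0,\epsilon_0]$ are the squares of the nonzero singular values of $\db_q$ and of $\db_{q-1}$.

By \eqref{diag}, the nonzero entries of the matrix of $\db_q$ lie in distinct rows and distinct columns. They are the numbers $d_i=s^{a_i}L^{b_i/2}$, one for each torsion summand of $M^{q+1}$. Order them so that $|d_1|\ge|d_2|\ge\cdots$ for small $s$.

Up to sign, each nonzero entry of $\Lambda^l\db_q/(d_1\cdots d_l)$ has the form $s^{a}L^{b/2}$ and has modulus at most $1$. So it is either constant or tends to $0$, and at least one entry is $\pm1$. Hence this matrix has a nonzero limit. The Gram matrices converge to positive definite matrices, so its operator norm has a positive limit.

If $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values of $\db_q$, that operator norm equals $\sigma_1\cdots\sigma_l/|d_1\cdots d_l|$. Taking quotients for successive $l$, we find that $\sigma_l^2/|d_l|^2$ has a positive limit. Finally $|s|^2=|t|^{2/N}$ and $L=N^{-1}\log|t|^{-2}$, and $\Box^q_t$ has the same spectrum as $\Delta_s^{n-q}$.
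\end{proof}

The next result is an analogue, for arbitrary coefficients, of Schmid's norm estimate \cite{Sch}.

\begin{corollary}\label{L2}
Let $e_i$ range over the cocycles attached to the free summands of $M^q$. For small $s\neq0$, the classes $L^{-k_i/2}[e_i]$ are a basis of $H^q(Y_s,K_{Y_s}\otimes F)$. Their Gram matrix for the $L^2$-metric converges to a positive definite matrix.
\end{corollary}

\begin{proof}
The cohomology, with its $L^2$-metric, is the quotient of the closed forms by the exact forms in the image of $P_s$. By Theorem \ref{model}, the exact forms are spanned by the $\varepsilon_z$. The closed forms are spanned by the $\varepsilon_z$ together with the $\varepsilon_i$ in question. So the Gram matrix of the classes is a Schur complement in a matrix that has a positive definite limit.
\end{proof}

\begin{remark}
Sections 2--5 do not use the K\"ahler condition. They use only that $\hat\mu$ is proper and is an embedding over $s\ne0$. Thus Theorem \ref{B} and Corollary \ref{L2} hold for any proper analytic one-parameter family of submanifolds of a compact Hermitian manifold, even if its total space is singular along the central fiber.
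\end{remark}

\section{\bf The divergent terms}

\begin{proof}[Proof of Theorem \ref{A}]
Relative duality \cite{RRV} gives an isomorphism
$$
\lambda(K_{X/S}\otimes F)\cong\lambda(\xi)^{(-1)^{n+1}}
$$
on $S$. On the smooth fibers it is Serre duality, so it preserves the $L^2$-metrics up to a constant factor. By flat base change, the pullback of $\lambda(K_{X/S}\otimes F)$ to $\bD$ is $\det Rp_*(\omega_{X'/\bD}\otimes F)$. If $\sigma'$ is a frame of this line bundle near $s=0$, then \eqref{Y} gives
\begin{equation}\label{red}
\log\tau(X_t,\xi)=\alpha(\xi)\log|t|^2+(-1)^n\log\|\sigma'\|_{L^2}^2+{\rm const}+o(1).
\end{equation}

By Lemma \ref{nf}(3), $\sigma_1=\bigotimes_ie_i^{(-1)^{q_i}}$ is a frame of $\det Rp_*\cW_n$. The canonical section of $\det Rp_*\cQ$ over $s\ne0$ has order $\chi(\cQ)$ at $0$. So we may take $\sigma'=s^{-\chi(\cQ)}\sigma_1$.

Over $s\neq0$, a pair with $y$ of degree $q$ and $\delta y=s^az$ contributes the factor $\pm s^{(-1)^qa}$ to $\sigma_1$. By Lemma \ref{nf}(3), the sum of the $a$ over these pairs is $\ell_{q+1}$. Hence
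$$
\sigma'=\pm s^{-\chi(\cQ)-\sum(-1)^q\ell_q}\bigotimes_{\rm free}[e_i]^{(-1)^{q_i}} .
$$
Corollary \ref{L2} now gives
$$
\log\|\sigma'\|_{L^2}^2=-\Big(\chi(\cQ)+\sum_q(-1)^q\ell_q\Big)\log|s|^2+\sum_q(-1)^qw_q\log L+{\rm const}+o(1).
$$
Substituting this into \eqref{red} proves the theorem.
\end{proof}

\begin{theorem}\label{top}
There is a real constant $c'$ such that
$$
\begin{aligned}
\log\frac{\tau(X_t,\xi)}{\tau_\sm(X_t,\xi)}={}&\Big(\alpha(\xi)-\frac{(-1)^n}N\chi(\cQ)\Big)\log|t|^2\\
&+(-1)^n\sum_kk\,\chi(\cG_k)\log\log|t|^{-2}+c'+o(1).
\end{aligned}
$$
Both coefficients depend on $\xi$ only through $\ch(\xi)$.
\end{theorem}

\begin{proof}
The Hodge star operator and the pairing of the nonzero eigenvalues by $\db$ give
\begin{equation}\label{dual}
\tau(X_t,K_{X_t}\otimes F)=\tau(X_t,\xi)^{(-1)^{n+1}},
\end{equation}
and the same holds for $\tau_\sm$.

Let $G^q(s)$ be the Gram matrix of the $\varepsilon_i(s)$ of degree $q$. The image of $P_s$ is a finite dimensional Hermitian complex with basis $\{L^{k_i/2}\varepsilon_i\}$. The metric on its determinant is the $L^2$-metric on the determinant of its cohomology multiplied by its torsion. Thus
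\begin{equation}\label{fin}
\begin{aligned}
\log\|\sigma_1\|^2_{L^2}&+\log\tau_\sm(X_t,K_{X_t}\otimes F)\\
&=\sum_kk\,\chi(\cG_k)\log L+\sum_q(-1)^q\log\det G^q(s).
\end{aligned}
\end{equation}
The formula follows from \eqref{red}, \eqref{dual}, \eqref{fin} and Theorem \ref{model}. The sheaves $\cQ$ and $\cG_k$ are tensor products of $F$ with sheaves independent of $\xi$. So the last assertion follows from the Riemann--Roch theorem for coherent sheaves.
\end{proof}

\section{\bf Normal crossings and the constant term}

In this section $X_0=D_1+\dots+D_r$ is reduced with simple normal crossings. We take $N=1$ and $Y=\pi^{-1}(\mathcal U)$. Then $\cQ=0$, and $\cG_k=\bigoplus_{|I|=k+1}K_{D_I}\otimes F$. We call a number \emph{local} if it depends on $(\xi,h_\xi)$ in the way stated for $A$ in Theorem \ref{C}. The number $\alpha(\xi)$ is local, and so is $\chi(D_I,\xi)$ for $|I|\ge2$.

We use the following consequence of the Bismut--Lebeau theorem \cite[Th.\,0.1]{BL} and the anomaly formula \cite{BGS}; compare \cite[\S5]{Y1}. Let $Z$ be a compact K\"ahler manifold and $D\subset Z$ a smooth divisor. Give $\cO(D)$ a metric, and denote its canonical section by $1_D$. For a holomorphic Hermitian bundle $\eta$ on $Z$, the residue sequence gives an isomorphism
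$$
\lambda(K_D\otimes\eta)\cong\lambda(K_Z(D)\otimes\eta)\otimes\lambda(K_Z\otimes\eta)^{-1}.
$$
The logarithm of the ratio of the squared Quillen metrics is
\begin{equation}\label{BL}
\int_Z\mathcal B(Z,D)\wedge\ch(\eta,h_\eta),\qquad\mathcal B(Z,D)=\beta_1\log\|1_D\|^2+\beta_2\wedge\delta_D .
\end{equation}
Here $\beta_1$ and $\beta_2$ are smooth forms on $Z$ and on $D$. They are given by universal local expressions in the metrics of $Z$ and $\cO(D)$, and they do not depend on $\eta$.

\begin{proof}[Proof of Theorem \ref{C}]
{\bf (Step 1)} Let $x=(x_I)\in H^q(X,\cG)$. For $\Theta\in\mathcal A(x)$, the component of $\Pi\Theta_\infty$ on $D_I$ is a smooth Dolbeault representative of $x_I$. Every tuple of smooth representatives occurs. Indeed, $D_I$ is embedded in $X$, so every smooth $K_{D_I}\otimes F$-valued form on $D_I$ is the residue of an elementary family whose other residues vanish. Hence $|x|_\infty^2=\sum_Ic_{|I|-1}\|x_I\|^2$, where $\|x_I\|$ is the norm of the harmonic representative.

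The weight filtration gives an isomorphism
\begin{equation}\label{iso}
\lambda(K_{X/S}\otimes F)_0\cong\bigotimes_I\lambda(K_{D_I}\otimes F).
\end{equation}
By Lemma \ref{nf}(2), it sends $\sigma_1(0)$ to $\pm\bigotimes x_i^{(-1)^{q_i}}$. Write this element as $\bigotimes\sigma_I$. Then
\begin{equation}\label{s1}
\lim_{s\to0}\sum_q(-1)^q\log\det G^q(s)=\sum_I\log\|\sigma_I\|^2_{L^2}+\sum_{k\ge1}\chi(\cG_k)\log c_k .
\end{equation}
The last sum is local. Renormalizing the $L^2$-metrics by factors that depend only on the dimension changes \eqref{fin} and \eqref{s1} by the same amount up to a local number.

{\bf (Step 2)} We describe \eqref{iso} in a second way. Identify $K_{X/S}|_{X_0}$ with $K_X(X_0)/K_X$. Choose a total order on the nonempty sets $I$ that refines inclusion. The partial sums of the subsheaves $K_X(\sum_{i\in I}D_i)$ then filter this quotient. These subsheaves are locally generated by monomials, so the residues identify the successive quotients with the $K_{D_I}$.

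Any two such orders are related by exchanges of adjacent incomparable sets. For such an exchange, the two-step subquotient concerned is a direct sum. So the induced isomorphism of determinants does not depend on the order, up to sign.

Ordering by $|I|$ gives \eqref{iso}. Ordering by $\sum_{i\in I}2^i$ expresses the same isomorphism as a composite of residue isomorphisms. These are the ones for the pairs $(X,D_i)$, and for the pairs $(D_I,D_I\cap D_i)$ with $i<\min I$. In both cases $\eta=F(D_1+\dots+D_{i-1})$.

{\bf (Step 3)} Let $V$ be a neighborhood of ${\rm Sing}\,X_0$, and choose a smaller neighborhood $V'\Subset V$. Give the bundles $\cO(X_t)$ metrics pulled back from $S$ and depending smoothly on $t$. Arrange that $\|1_{X_t}\|=1$ outside the preimage of a small disc around $0$.

If this disc is small enough, then away from $V'$ its preimage is a disjoint union of pieces, one around each $D_i$. So we can choose metrics on the $\cO(D_i)$ with two properties. Their product is the metric of $\cO(X_0)$, and the supports of the functions $\log\|1_{D_i}\|$ are pairwise disjoint outside $\overline{V'}$.

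The residue isomorphism
$$
\lambda(K_{X/S}\otimes F)_t\cong\lambda(K_X(X_t)\otimes F)\otimes\lambda(K_X\otimes F)^{-1}
$$
is holomorphic in $t\in\mathcal U$. The Quillen metric on its right side is smooth in $t$ \cite{BGS}. Apply \eqref{BL} to $(X,X_t)$ and to the pairs of Step 2. We get
$$
\log\|\sigma_1(t)\|_Q^2-\sum_I\log\|\sigma_I\|_Q^2=\int_X(\mathcal B(X,X_t)-\mathcal B_0)\wedge\ch(F,h_F)+o(1),
$$
where the current $\mathcal B_0$ does not depend on $F$.

By the choice of the metrics, $\mathcal B_0=\sum_i\mathcal B(X,D_i)$ outside $\overline{V'}$. There this current is also the limit of $\mathcal B(X,X_t)$. So we may multiply the integrand by a cutoff function supported in $V$ and equal to $1$ near $\overline{V'}$. By \eqref{Y} and duality, the left side minus $(-1)^{n+1}\alpha(\xi)\log|t|^2$ has a limit. Since $V$ was arbitrary, this limit $A'$ is local. Thus
\begin{equation}\label{s3}
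\log\|\sigma_1(t)\|_Q^2=(-1)^{n+1}\alpha(\xi)\log|t|^2+\sum_I\log\|\sigma_I\|_Q^2+A'+o(1).
\end{equation}

{\bf (Step 4)} Subtract \eqref{fin} from \eqref{s3} and use \eqref{s1}. Up to a local constant and $o(1)$, the logarithm of $(\tau/\tau_\sm)(X_t,K_{X_t}\otimes F)$ equals
$$
(-1)^{n+1}\alpha(\xi)\log|t|^2+\sum_I\log\tau(D_I,K_{D_I}\otimes F)-\sum_kk\,\chi(\cG_k)\log L .
$$
Multiply by $(-1)^{n+1}$. Apply \eqref{dual} on $X_t$ and on each $D_I$, and use the identity $\chi(D_I,K_{D_I}\otimes F)=(-1)^{n+1-|I|}\chi(D_I,\xi)$. This gives the theorem.
\end{proof}

\section{\bf Special cases and examples}

\subsection*{Semi-positive bundles}
Suppose that $F$ is Nakano semi-positive near $X_0$. The manifold $Y$ is K\"ahler near $Y_0$. By the Grauert--Riemenschneider vanishing theorem,
$$
R^qp_*\cW_n=R^qf_*(\omega_f\otimes\mu^*F),
$$
and this sheaf is torsion free by Takegoshi \cite{Ta}. So all the $\ell_q$ vanish. Hence $\kappa$ is topological, and every type has $a=0$. In particular the expansion of \cite{Y2}, \cite{Y3} holds, up to $o(1)$, without projectivity.

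For the Laplacian on functions, the relevant summands lie in $M^n$. Since $H^q(X,\cG_k)=0$ for $q>n-k$, their type is $(0,-1)$. So each small eigenvalue is asymptotic to $C/\log|t|^{-2}$, in agreement with \cite{DY} and \cite{Cao}.

\subsection*{Isolated critical points}
Suppose that $X_0$ has isolated singularities with total Milnor number $\mu_0$. Then $\alpha(\xi)=(-1)^n{\rm rk}(\xi)\,\mu_0/(n+2)!$ by \cite[Th.\,8.1]{Y1}. The sheaf $\cQ$ has finite length, which is proportional to ${\rm rk}(\xi)$. For $\xi=\cO_X$ we get
$$
\kappa=(-1)^n\Big(\frac{\mu_0}{(n+2)!}-\frac{{\rm length}\,\cQ}{N}\Big).
$$
This has the form of the formula of \cite{EF}, with ${\rm length}\,\cQ/N$ in the place of the spectral genus.

\subsection*{Other orders of magnitude}
Let $Z\to S$ be a projective family of relative dimension $n-1\ge1$, with $Z$ smooth and $Z_0$ reduced with simple normal crossings. Let $C$ be an elliptic curve, and put $X=Z\times C$.

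Let $\varphi\colon F_1\to F_2$ be an injective morphism of line bundles on $Z$, and let $0\ne\vartheta\in H^1(C,\cO)$. Let $F$ be the extension of $F_1$ by $F_2$ on $X$ with class $\varphi\otimes\vartheta$. Twist both $F_i$ by an ample bundle, so that the sheaves $\cW_k$ formed on $Z$ with coefficients $F_i$ have no higher direct images. Let $N_i$ be the free graded $\mathbb C\{\hbar\}$-module formed from their direct images. The K\"unneth formula gives an exact sequence
$$
N_1\stackrel{\varphi}{\longrightarrow}N_2\longrightarrow M^1\longrightarrow N_1\longrightarrow0 .
$$

A homogeneous basis of $N_i$ is obtained by lifting a basis of $H^0(Z_0,\omega_{Z_0}\otimes F_i)$ adapted to the weight filtration. Suppose that $\varphi$ is diagonal in such bases. An entry $\varphi v=t^av'$, with $v$ and $v'$ of weights $k$ and $k'$, then gives a torsion summand of type $(a,k'-k)$, unless $a=0$ and $k=k'$.

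(i) Suppose that $n$ components of $Z_0$ pass through one point. Take $\varphi=t^a\varphi_0$ near $Z_0$, where $\varphi_0$ vanishes on ${\rm Sing}\,Z_0$ but on no component of $Z_0$. Multiplication by $\varphi_0$ is injective on sections over $Z_0$, and its image has weight $0$. So every type $(a,-k)\neq(0,0)$ with $0\le k\le n-1$ occurs. For $a=0$ we obtain eigenvalues of order $(\log|t|^{-1})^{-k}$ for each $1\le k\le n-1$.

(ii) Let $n=2$, $Z_0=D_1+D_2$ with $D_1\cap D_2\neq\emptyset$, $F_2=F_1(D_1)$ and $\varphi=1_{D_1}$. Choose sections $v'$ with coefficients in $F_2$ that restrict to an adapted basis on $D_1$. Choose sections $v$ with coefficients in $F_1$ that restrict to an adapted basis on $D_2$. Take those of weight $0$ to vanish on the other component. Then $\{t\varphi^{-1}v',v\}$ and $\{v',\varphi v\}$ are adapted bases, in which $t\varphi^{-1}v'$ and $\varphi v$ have weight $0$. The sections $v'$ of weight $1$ give the type $(1,1)$. So there is an eigenvalue of order $|t|^2\log|t|^{-1}$.

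\section{\bf Two estimates for fiber integrals}

For sections of $\omega_f\otimes B$, put $(\phi,\psi)_s=\int_{Y_s}i^{n^2}\phi\wedge\bar\psi$, where the coefficients are paired by the metric of $B$. Use the analogous pairing on each $D_I$.

\begin{lemma}\label{fib}
Let $\phi$ and $\psi$ be smooth sections of $\omega_f\otimes B$ with compact support, and let $\phi$ have weight $\le k$. Then
$$
\lim_{s\to0}L^{-k}(\phi,\psi)_s=c_k\sum_{|I|=k+1}(\res_I\phi,\res_I\psi),
$$
and the integrals on the right converge absolutely. Moreover, for small $s$,
$$
(\phi,\phi)_s\le CL^k\|\phi\|_{C^1}^2 ,
$$
where $C$ depends only on a compact set containing the support of $\phi$.
\end{lemma}

\begin{proof}
By a partition of unity, we may work in a polydisc of radius at most $1$ on which $f=z_0\cdots z_r$. Write $z_i=e^{-x_i/2+\sqrt{-1}\vartheta_i}$ for $i\le r$. On $Y_s$ we have $x_i\ge0$ and $\sum x_i=L$. The square of the form \eqref{gen} is $\prod dx_i\,d\vartheta_i$, with any one index omitted, times the Lebesgue measure in the remaining coordinates. The integrand is this measure times a smooth function $h$ that vanishes on $D^{(k+1)}$.

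If $r<k$, the integral is $O(L^r)$, and there is no residue. Let $r\ge k$. Up to a null set, $Y_s$ is the disjoint union of the regions
$$
R_I=\{x_i\ge x_l\text{ for all }i\in I,\ l\notin I\},\qquad I\subset\{0,\dots,r\},\quad|I|=k+1 .
$$
On $R_I$, the distance to $D^{(k+1)}$ is at most $C\min_{l\notin I}|z_l|$, where $l$ ranges over $\{0,\dots,r\}\setminus I$. Hence
$$
|h|\le C\|h\|_{C^1}\exp(-\tfrac12\max_{l\notin I}x_l),
$$
with the convention that the last factor is $1$ if $r=k$. This bound is integrable in $(x_l)_{l\notin I}$.

Fix all the coordinates other than $(z_i)_{i\in I}$. The corresponding slice of $R_I$ is the product of a $k$-simplex and a $k$-torus. Its volume is at most $c_kL^k$, and is asymptotic to $c_kL^k$. Outside a part of relative volume $o(1)$, the coordinates $z_i$ with $i\in I$ tend to $0$. So $L^{-k}$ times the integral of $h$ over the slice tends to $c_kh|_{D_I}$. Dominated convergence gives the limit formula. The same domination gives the last estimate.
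\end{proof}

\begin{lemma}\label{neck}
Let $\Omega\subset Y$ be open. Let $v_s\in\Gamma(\Omega,\omega_f)$ be uniformly bounded on compact sets, and suppose that $\int_{Y_s\cap\Omega}|v_s|^2$ is bounded. Then $v_s|_{D^{(k)}}=O(L^{-k/2})$, uniformly on compact subsets of $\Omega\cap D^{(k)}$.
\end{lemma}

\begin{proof}
By the maximum principle on each $D_I$ with $|I|=k+1$, it suffices to work near a point of $D_I\setminus D^{(k+1)}$. Take a small polydisc with coordinates $(z_0,\dots,z_k,y)$ and $f=z_0\cdots z_k$. Let $h_s(z,y)$ be the coefficient of $v_s$ with respect to \eqref{gen}.

Average $h_s$ over the torus of rotations of $(z_0,\dots,z_k)$ that preserve $f$. The average is a power series in $z_0\cdots z_k$, whose coefficients are holomorphic in $y$. On $Y_s$ it is therefore a function $\tilde h_s(y)$ of $y$ alone. By Cauchy's estimates, $\tilde h_s(y)=h_s(0,y)+O(|s|)$.

Averaging does not increase the $L^2$-norm on $Y_s$. For fixed $y$, the volume of $Y_s$ in the polydisc is at least a positive constant times $L^k$. Hence $\int|\tilde h_s(y)|^2dy=O(L^{-k})$, and so $\int|h_s(0,y)|^2dy=O(L^{-k})$. The mean value inequality gives the uniform bound on a smaller polydisc.
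\end{proof}

\end{document}
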